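\documentclass[reqno, 11pt, letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sone}{\mathfrak{S}_1}
\newcommand{\Stwo}{\mathfrak{S}_2}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Well-posedness for the pseudo-relativistic NLS up to the quintic power]{Well-posedness in the energy space for the pseudo-relativistic nonlinear Schr\"odinger equation up to the quintic power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the one-dimensional pseudo-relativistic Schr\"odinger equation and the half-wave equation with nonlinearity $\pm|u|^{p-1}u$ are well-posed in the energy space $H^{1/2}(\R)$ for $3\le p\le5$. Uniqueness is unconditional, and regularity persists as long as the $H^{1/2}$ norm stays bounded. In particular, smooth solutions of the defocusing quintic equation are global. To our knowledge, the energy space theory was limited to $p\le3$, and global regularity to $p\le4$. As a consequence, the solitary waves of Bellazzini--Georgiev--Visciglia and Hong--Jin are orbitally stable with no assumption on the flow. The main tool is a Morawetz estimate for the singular values of a Hankel operator, which obeys an approximate Lax equation although the problem is not integrable.
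\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the pseudo-relativistic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu=\sqrt{m^2-\partial_x^2}\,u+\nu|u|^{p-1}u,\qquad (t,x)\in I\times\R,
\end{equation}
where $m\ge0$, and $\nu=1$ (defocusing) or $\nu=-1$ (focusing). The case $m=0$ is the half-wave equation. The mass and the energy,
$$\mathcal M(u)=\int_\R|u|^2dx,\qquad \mathcal E(u)=\frac12\int_\R\bar u\sqrt{m^2-\partial_x^2}\,u\,dx+\frac{\nu}{p+1}\int_\R|u|^{p+1}dx,$$
are formally conserved, so the natural phase space is $H^{1/2}(\R)$. By a \textit{weak solution} on a compact interval $I$ we mean a distributional solution in $L^\infty(I;H^{1/2})$. It is automatically continuous with values in $H^s$ for $s<\frac12$.

Every power $p$ is energy-subcritical, but the Cauchy theory is known only for small $p$. The reason is that $H^{1/2}(\R)$ does not embed in $L^\infty(\R)$, and the equation has no dispersion at high frequencies to make up for this. Suppose that $\|u\|_{H^{1/2}}\lesssim1$ and $\|u\|_{H^1}=e^K$ with $K$ large. The Brezis--Gallou\"et inequality \cite{BG} gives $\|u\|_{L^\infty}\lesssim K^{1/2}$, and the energy method gives $\dot K\lesssim K^{(p-1)/2}$. This prevents blow-up only if $p\le3$. Yudovich's uniqueness argument \cite{Yu} stops at the same exponent. In this way the cubic equation is well-posed in $H^{1/2}$ \cite{GG2,KLR,FMO}, and its dynamics has been studied in depth (see \cite{KLR,Park,Chen}). Ozawa and Visciglia \cite{OV} gained one power by means of a modified energy, and obtained global $H^1$ solutions for $p=4$. Bellazzini, Georgiev and Visciglia \cite{BGV} pointed out that no global result was available for $p>4$. We know of no later progress on this question, and of no uniqueness theorem for weak solutions when $p>3$.

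This gap affects the theory of solitary waves. For $m>0$ and mass-supercritical powers, local energy minimizers were constructed in \cite{BGV}. Their stability was proved there for $H^1$ perturbations, under the \textit{hypothesis} that an $H^1$ solution which is bounded in $H^{1/2}$ is global. The hypothesis was verified for $p=4$. Hong and Jin \cite{HJ} showed for $3\le p<5$ that the minimizer is unique in the non-relativistic regime. They deduced its orbital stability, taking well-posedness in $H^{1/2}$ as their starting point.

Our main result supplies the Cauchy theory in this whole range, and at the quintic endpoint.

\begin{theorem}[Well-posedness in the energy space]\label{thm:main}
Let $3\le p\le5$, $m\ge0$ and $\nu=\pm1$. For every $u_0\in H^{1/2}(\R)$, equation \eqref{NLS} has a maximal solution $u\in C((-T_-,T_+);H^{1/2})$ with $u(0)=u_0$ and the following properties.
\begin{enumerate}[(i)]
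\item Every weak solution with initial datum $u_0$ is a restriction of $u$.
\item Mass and energy are conserved. On compact subintervals of $(-T_-,T_+)$, the solution depends continuously on $u_0$ in the $H^{1/2}$ topology.
\item If $T_+<\infty$, then $\|u(t)\|_{H^{1/2}}\to\infty$ as $t\to T_+$, and likewise for $T_-$.
\item If $u_0\in H^s$ with $\frac12<s\le2$, then $u\in C((-T_-,T_+);H^s)$. For $p\in\{3,5\}$ this holds for all $s>\frac12$.
\end{enumerate}
In particular, the defocusing equation is globally well-posed in these spaces.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Parts (iii) and (iv) prove the hypothesis of \cite{BGV} in one dimension for $3\le p\le5$.
\item The same proof gives global well-posedness of the quintic Szeg\H{o} equation on the line (Appendix \ref{sec:szego}).
\item Our method does not reach $p>5$, and that case remains open. We also do not decide whether $T_+$ can be finite in the focusing case for $p>3$.
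\end{enumerate}
\end{remark}

We turn to the solitary waves, in the normalization of \cite{HJ}. Let $\mathcal H_c=\sqrt{c^4/4-c^2\partial_x^2}-c^2/2$, and consider
\begin{equation}\label{cNLS}
i\partial_tu=\mathcal H_cu-|u|^{p-1}u,\qquad \mathcal E_c(u)=\tfrac12\|\sqrt{\mathcal H_c}u\|_{L^2}^2-\tfrac1{p+1}\|u\|_{L^{p+1}}^{p+1}.
\end{equation}
For $3\le p<5$, $M>0$ and large $c$, let $Q_c$ be the positive even minimizer of
$$\mathcal J_c(M)=\inf\Big\{\mathcal E_c(u):\ \mathcal M(u)=M,\ \|\sqrt{\mathcal H_c}u\|_{L^2}\le c^{\frac{p+3}{2(p-1)}}\Big\}.$$

\begin{theorem}[Unconditional orbital stability]\label{thm:stab}
Let $3\le p<5$ and $M>0$, and let $c$ be sufficiently large. For each $\epsilon>0$ there is $\delta>0$ with the following property. If $\|u_0-Q_c\|_{H^{1/2}}<\delta$, then \eqref{cNLS} has exactly one solution in $L^\infty_{\rm loc}(\R;H^{1/2})$ with datum $u_0$, and
$$\sup_{t\in\R}\ \inf_{\theta,x_0\in\R}\|u(t)-e^{i\theta}Q_c(\cdot-x_0)\|_{H^{1/2}}<\epsilon .$$
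\end{theorem}

Both theorems follow from one estimate, in which only one of the two solutions is regular.

\begin{proposition}[Difference estimate]\label{prop:diff}
Let $3\le p\le5$, $R\ge1$ and $\epsilon>0$. There are $T_0\in(0,1]$ and $K_0\ge1$ such that the following holds for $T\le T_0$ and $K\ge K_0$. Let $u,v$ be weak solutions of \eqref{NLS} on $[0,T]$ with $v\in C([0,T];H^1)$ and
\begin{equation}\label{standing}
\|u(t)\|_{H^{1/2}}\le R,\qquad\|v(t)\|_{H^{1/2}}\le R,\qquad \|v(t)\|_{H^1}\le e^K\qquad(0\le t\le T).
\end{equation}
Then $\|u(t)-v(t)\|_{H^{1/4}}\le e^{\epsilon K}\|u(0)-v(0)\|_{H^{1/4}}$ for $0\le t\le T$.
\end{proposition}

The idea is that $v$ may reach the height $K^{1/2}$, but cannot keep it along a light ray. In a frame moving to the right, the positive frequency part of $v$ is close to a function $\phi$ that nearly solves a Szeg\H{o} equation. For $p=3$, the Hankel operator with symbol $\phi$ satisfies a Lax equation. For general $p$ we show that it does so up to a trace class error, which is smaller than the main term by two powers of the amplitude. Only $O(\lambda^2)$ singular values exceed $1/\lambda$, because the Hilbert--Schmidt norm is controlled by the energy. We show that the corresponding singular vectors flow through each point $x$ at a rate essentially proportional to $\nu|\phi(t,x)|^{p-1}$. This current has a sign and a limited supply, so the effective amplitude drops from $K^{1/2}$ to $K^{1/3}$. Together with the gain of one power as in \cite{OV}, this amounts to $\dot K\lesssim K^{(p-2)/3}$, which is enough for $p\le5$.

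\begin{remark}
Several ingredients have precedents. The Lax pair of the cubic Szeg\H{o} equation is due to G\'erard and Grellier \cite{GG1}; see Pocovnicu \cite{Po} for the line and Thirouin \cite{Th} for a quadratic equation. The link with the half-wave equation appears in \cite{GG2}. The identity behind the current is a case of the Helton--Howe trace formula \cite{HH}, and Lemma \ref{lem:chain} is in the spirit of Peller's trace class criterion \cite{Pe}. Section \ref{sec:interaction} is modeled on the interaction Morawetz estimate \cite{CKSTT}, and Section \ref{sec:diff} on Alinhac's ghost weight \cite{Al}. We prove the forms of these ideas that we need.
\end{remark}

\subsection{Organization of this paper}
Section \ref{sec:pre} collects estimates for compositions and Poisson extensions. Section \ref{sec:chiral} removes the left-moving waves, and Section \ref{sec:weight} contains the Morawetz estimate. We prove Proposition \ref{prop:diff} in Section \ref{sec:diff}, Theorem \ref{thm:main} in Section \ref{sec:wp}, and Theorem \ref{thm:stab} in Section \ref{sec:stab}. The appendix treats the Szeg\H{o} equation.

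\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
We write $D=-i\partial_x$, $\hat g(\xi)=\int e^{-ix\xi}g\,dx$, $\Pi_+=\mathbf 1_{D\ge0}$, $\Pi_-=1-\Pi_+$, $g_\pm=\Pi_\pm g$ and $\Delta_hg=g(\cdot+h)-g$. The operator $L_m=\sqrt{m^2+D^2}-|D|$ maps $H^s$ to $H^{s+1}$. The symbols $\partial,\bar\partial$ are the Wirtinger derivatives. The function
$$f(\zeta)=\nu|\zeta|^{p-1}\zeta$$
is $C^3$ on $\mathbb C=\R^2$, with $|\nabla^kf|\lesssim|\zeta|^{p-k}$ for $k\le3$. The derivative $\partial f=\nu\frac{p+1}2|\zeta|^{p-1}$ is real. We denote the trace class by $\Sone$ and the Hilbert--Schmidt class by $\Stwo$.

In Sections \ref{sec:pre}--\ref{sec:diff}, $K$ is large, $T\le1$, and
\begin{equation}\label{parameters}
\boxed{\quad a=K^{1/3},\qquad N=K^{40},\qquad y_0=e^{-3K},\qquad y_1=N^{-2}.\quad}
\end{equation}
Implicit constants may depend on $p,m,R$ and on fixed exponents, but never on $K$ or $T$.

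\subsection{Compositions}

\begin{lemma}\label{lem:comp}
\begin{enumerate}[(i)]
\item Let $F\in C^1(\mathbb C)$ satisfy $F(0)=0$ and $|\nabla F|\lesssim1+|\zeta|^4$, and let $s<\frac12$ and $2\le q<\infty$. If $\|g\|_{H^{1/2}}\lesssim1$, then $\|F(g)\|_{H^s}+\|F(g)\|_{L^q}\lesssim1$. If also $g$ depends on $t$ and $\|\partial_tg\|_{H^{-1/2}}\lesssim1$, then
$$\|F(g)(t',\cdot+h)-F(g)(t)\|_{L^2}\lesssim(|t-t'|+|h|)^s\qquad(|t-t'|,|h|\le1).$$
\item We have $\|g\|_{L^\infty}\lesssim K^{1/2}\|g\|_{H^{1/2}}+e^{-2K}\|g\|_{H^1}$. If $\|g_j\|_{H^{1/2}}\lesssim1$ and $\|g_j\|_{H^1}\lesssim K^2e^K$ for $j=1,2$, then $\|g_j\|_{L^\infty}\lesssim K^{1/2}$, $\|f(g_j)\|_{H^s}\lesssim K^2\|g_j\|_{H^s}$ for $s=\frac12,1$, and
\begin{equation}\label{lip}
\|f(g_1)-f(g_2)\|_{H^{1/2}}\lesssim K^2\|g_1-g_2\|_{H^{1/2}}+e^{-K/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The shifted function $\tilde g=g(t',\cdot+h)$ satisfies $\|\tilde g-g(t)\|_{L^2}\lesssim(|t-t'|+|h|)^{1/2}$. H\"older's inequality and the embeddings $H^{1/2}\subset L^q$ give $\|F(\tilde g)-F(g)\|_{L^2}\lesssim\|\tilde g-g\|_{L^2}^\theta$ for each $\theta<1$. All assertions follow.

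(ii) For the first inequality, split the Fourier integral at $|\xi|=e^{4K}$. For the others, use $\|g\|_{H^{1/2}}^2\approx\|g\|_{L^2}^2+\int_{|h|<1}\|\Delta_hg\|_{L^2}^2h^{-2}dh$ and
$$|\Delta_h(f(g_1)-f(g_2))|\lesssim K^2|\Delta_h(g_1-g_2)|+K^{3/2}\|g_1-g_2\|_{L^\infty}(|\Delta_hg_1|+|\Delta_hg_2|).\qedhere$$
\end{proof}

\subsection{Poisson extensions}
Let $\HH=\{z=x+iy:y>0\}$, with hyperbolic distance $d(z,z')$ and measure $d\mu=y^{-2}dxdy$. Put $z^h=x+ie^hy$ and $I_z=(x-y,x+y)$. For a function $g$ on $\R$, let
$$\av g_z=\frac1\pi\int_\R\frac{y\,g(s)}{|s-z|^2}\,ds,\qquad\gamma_g(z)=y\,|\nabla\av g_z|.$$
By Plancherel's theorem and the harmonicity of $\nabla\av g$,
\begin{equation}\label{submean}
\int y^{1-2s}\gamma_g^2\,d\mu=c_s\|g\|_{\dot H^s}^2\quad(0\le s<1),\qquad \gamma_g(z)^2\lesssim\int_{d(z,z')<1}\gamma_g^2\,d\mu .
\end{equation}
Thus, if $\|g\|_{H^{1/2}}\lesssim1$, then $\gamma_g\lesssim1$, and hence
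\begin{equation}\label{bloch}
|\av g_z-\av g_{z'}|\lesssim d(z,z'),\qquad|\av g_z|\lesssim1+\log_+(1/y).
\end{equation}

\begin{lemma}[Local oscillation]\label{lem:osc}
If $\|g\|_{H^{1/2}}\lesssim1$, there is a function $0\le B_g\lesssim1$ on $\HH$ such that
\begin{equation}\label{osc}
\Big(\frac1y\int_{I_z}|g-\av g_z|^{10}\Big)^{\frac1{10}}\lesssim B_g(z),\qquad
\big\langle|g-\av g_z|^q\big\rangle_z\lesssim B_g(z)^{3/2}\quad(\tfrac32\le q\le10).
\end{equation}
Moreover, for every weight with $\omega(z)\lesssim(1+d(z,z'))^4\omega(z')$,
\begin{equation}\label{LP}
\int\omega B_g^2\,d\mu\lesssim\int\omega\gamma_g^2\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Let $b(z)$ be the first expression in \eqref{osc}, and let $\Sigma_z=\{z':|x'-x|<3y,\ y'<3y\}$. For $y'\le y$, let $n(y')^2$ be the integral of $\gamma_g^2\,d\mu$ over the part of $\Sigma_z$ at heights between $y'/3$ and $3y'$. By \eqref{submean}, $\gamma_g(s+iy')\lesssim n(y')$ for $s\in I_z$, and $\int_{I_z}\gamma_g(s+iy')^2ds\lesssim y'n(y')^2$. Therefore
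$$\Big(\frac1y\int_{I_z}\gamma_g(s+iy')^{10}ds\Big)^{\frac1{10}}\lesssim(y'/y)^{\frac1{10}}n(y').$$
For almost every $s\in I_z$ we have $|g(s)-\av g_z|\lesssim n(y)+\int_0^y\gamma_g(s+iy')\frac{dy'}{y'}$. The Minkowski and Cauchy--Schwarz inequalities yield
$$b(z)^2\lesssim\int_{\Sigma_z}(y'/y)^{\frac1{10}}\gamma_g(z')^2\,d\mu(z')\lesssim1 .$$
For fixed $z'$ and $k\ge0$, the points $z$ with $z'\in\Sigma_z$ and $y\approx2^ky'$ have measure $O(1)$ and satisfy $d(z,z')\lesssim1+k$. Hence \eqref{LP} holds with $b$ in place of $B_g$.

Set $b_k(z)=b(x+i2^ky)$ and $B_g=\sum_{k\ge0}2^{-3k/5}b_k$. A change of variables gives $\|b_k\|_{L^2(\omega d\mu)}\lesssim(1+k)^22^{k/2}\|b\|_{L^2(\omega d\mu)}$, which proves \eqref{LP}. Next, $|\av g_{x+i2^{k+1}y}-\av g_{x+i2^ky}|\lesssim b_k+b_{k+1}$. So the $L^q$ average of $g-\av g_z$ over $(x-2^ny,x+2^ny)$ is
$$\lesssim\sum_{k\le n}b_k\lesssim\min\{n+1,\,2^{3n/5}B_g\}.$$
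It follows that $\langle|g-\av g_z|^q\rangle_z\lesssim\sum_n2^{-n}(n+1)^{q}2^{9n/10}B_g^{3/2}\lesssim B_g^{3/2}$.
\end{proof}

\begin{lemma}[Weighted embeddings]\label{lem:emb}
Let $\Omega=y^{1/2}\Omega_0$, where $0<\Omega_0(z)\lesssim e^{d(z,z')/10}\Omega_0(z')$. Let $g\in L^2$ and $\Xi^2=\int\Omega\gamma_g^2\,d\mu$. Then:
\begin{enumerate}[(i)]
\item $\Omega(z)\av{|g|^3}_z^{2/3}\lesssim\Xi^2$;
\item if $\|g\|_{H^{1/2}}\lesssim1$, then $\Omega(z)|\av g_z|^3\lesssim\Xi^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{submean}, the function $k=\Omega^{1/2}\gamma_g$ satisfies $k\lesssim\Xi$ and $\int k(s+iy')^2ds\lesssim y'\Xi^2$.

(i) For $z'=s+iy'$ we have $e^{d(z,z')}\lesssim(1+|s-x|/y)^2\max\{y/y',y'/y\}$. Hence
$$\frac{y}{|s-z|^2}\Big(\frac{\Omega(z)}{\Omega(z')}\Big)^{3/2}\lesssim\frac1y\Big(1+\frac{|s-x|}y\Big)^{-\frac{17}{10}}\Big(\frac y{y'}\Big)^{\frac34}\max\Big\{\frac y{y'},\frac{y'}y\Big\}^{\frac3{20}}.$$
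We use $\int k^3ds\lesssim y'\Xi^3$ when $y'\le y$, and $k\lesssim\Xi$ when $y'\ge y$. This gives
$$\Omega(z)^{3/2}\big\langle\gamma_g(\cdot+iy')^3\big\rangle_z\lesssim\min\{y'/y,\,y/y'\}^{1/10}\,\Xi^3 .$$
Since $|g(s)|\le\int_0^\infty\gamma_g(s+iy')\frac{dy'}{y'}$ almost everywhere, Minkowski's inequality proves (i).

(ii) For $h\ge0$ we have $\gamma_g(z^h)\lesssim\min\{1,\Xi\,\Omega(z)^{-1/2}e^{-h/5}\}\le(\Xi\,\Omega(z)^{-1/2}e^{-h/5})^{2/3}$. Now use $|\av g_z|\le\int_0^\infty\gamma_g(z^h)\,dh$.
\end{proof}

\subsection{The moving frame}
In Sections \ref{sec:chiral}--\ref{sec:diff} we assume \eqref{standing}, and we replace $u(t,x)$ and $v(t,x)$ by $u(t,x+t)$ and $v(t,x+t)$ without changing notation. Equation \eqref{NLS} becomes
\begin{equation}\label{frame}
i\partial_tv_+=\Pi_+f(v)+L_mv_+,\qquad i(\partial_t-2\partial_x)v_-=\Pi_-f(v)+L_mv_-,
\end{equation}
and the same holds for $u$.

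\section{Reduction to right-moving waves}\label{sec:chiral}

Write $v=\psi+r$ with $r=\mathbf 1_{D<-N}v$. Then $\|r\|_{L^2}\lesssim N^{-1/2}$. The function $r$ need not be small in $H^{1/2}$, but its effect on $v_+$ averages out in time.

\begin{lemma}\label{lem:chiral}
There is $\phi\in C([0,T];H^1)$, with Fourier support in $[-N,\infty)$, such that
$$\|\phi\|_{H^{1/2}}\lesssim1,\qquad\|\phi\|_{H^1}\lesssim K^2e^K,\qquad\|\phi-\psi\|_{L^\infty}\lesssim1,$$
$\phi_+\in C^1([0,T];H^1)$, and
\begin{equation}\label{szego-approx}
i\partial_t\phi_+=\Pi_+f(\phi)+F_0+F_1,\qquad\|F_0\|_{H^{1/2}}\lesssim K^{-4},\quad\|F_1\|_{H^{3/2}}\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z(t)=\int_0^t(f(v)-f(\psi))\,dt'$ and $\phi=\psi+i\Pi_+Z$. The equation in \eqref{szego-approx} holds with $F_0=\Pi_+(f(\psi)-f(\phi))$ and $F_1=L_mv_+$. Also $\|Z\|_{H^1}\lesssim K^2e^K$. By Lemma \ref{lem:comp}(ii), it suffices to prove
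\begin{equation}\label{Z}
\|Z(t)\|_{H^{1/2}}\lesssim K^{-6}.
\end{equation}

Divide $[0,t]$ into $O(K^{10})$ intervals $[t_0,t_0+\tau]$ with $\tau\le K^{-10}$. The right sides of \eqref{frame} are $O(K^2)$ in $H^{1/2}$. On each interval, replace $v_+$ by $g=v_+(t_0)$. Replace $\psi_-$ and $r$ by the translates by $2(t'-t_0)$ of $\psi_0=\psi_-(t_0)$ and $r_0=r(t_0)$. This changes $v$ and $\psi$ by $O(K^{-8})$ in $H^{1/2}$. By \eqref{lip}, it changes the integrand of $Z$ by $O(K^{-6})$. The integral over the interval becomes
$$J(x)=\frac12\int_x^{x+2\tau}G(g(x),s)\,ds,\qquad G(\zeta,s)=f(\zeta+\psi_0(s)+r_0(s))-f(\zeta+\psi_0(s)).$$
For $|\zeta|\lesssim K^{1/2}$ we have $|G|+|\nabla_\zeta G|\lesssim K^2|r_0(s)|$. In $\Delta_hJ$ we estimate separately the change of $g(x)$ and the change of the limits of integration. We find
$$\|J\|_{L^2}\lesssim K^2\|r_0\|_{L^2},\qquad\|\Delta_hJ\|_{L^2}\lesssim K^2\|r_0\|_{L^2}\big(\|\Delta_hg\|_{L^2}+|h|\big).$$
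Thus $\|J\|_{H^{1/2}}\lesssim K^2N^{-1/2}=K^{-18}$. Summing over the intervals gives \eqref{Z}.
\end{proof}

\section{A Morawetz estimate for Hankel operators}\label{sec:weight}

Let $\phi$ be given by Lemma \ref{lem:chiral}, and set
$$\Phi(t,z)=\av{\phi(t)}_z,\qquad A=1+|\Phi|,\qquad B=B_\phi,\qquad\mathcal D(t)=\int A^{p-3}B^2\,d\mu .$$
By \eqref{bloch}, the weights $A^q$ with $0\le q\le4$ are admissible in \eqref{LP}. We have $A\lesssim K^{1/2}$ everywhere. For $y\ge y_1$, H\"older's inequality gives $\av{|\phi|^{p-1}}_z\lesssim y_1^{-1/80}\||\phi|^{p-1}\|_{L^{80}}$. Therefore
\begin{equation}\label{top}
A^{p-1}+\av{|\phi|^{p-1}}_z\lesssim K\qquad(y\ge y_1).
\end{equation}
The goal of this section is the following result.

\begin{proposition}[Morawetz weight]\label{prop:weight}
There are a real function $\rho_0(t,z)$, which is $C^1$ in $t$ with $\partial_t\rho_0$ bounded, and a function $\Upsilon_0(t)\ge0$, such that
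\begin{gather}
y|\nabla_z\rho_0|\lesssim a,\qquad|\rho_0|\lesssim a\min\{K,\log_+(1/y)\},\label{rho1}\\
\partial_t\rho_0\ge A^{p-1}-\Upsilon_0(t),\qquad\int_0^T\Upsilon_0\,dt\lesssim a^4\sqrt T.\label{rho2}
\end{gather}
\end{proposition}

In particular $\int_0^TA(t,z)^{p-1}dt\lesssim K^{4/3}$ for every $z$. For $p=5$, the pointwise bound gives only $K^2T$.

\subsection{An approximate Lax equation}
Let $P=\mathbf 1_{D>N}$ and $P_0=\mathbf 1_{0\le D\le N}$, so that $P^\perp=P_0+\Pi_-$. We identify functions with multiplication operators on $L^2(\R)$. The commutator $[P,g]$ has the kernel
\begin{equation}\label{kernel}
\frac{e^{iN(s_1-s_2)}}{2\pi i}\,\frac{g(s_1)-g(s_2)}{s_1-s_2},
\end{equation}
so $\|[P,g]\|_{\Stwo}\approx\|g\|_{\dot H^{1/2}}$. Put
$$V=(\partial f)(\phi),\qquad W=(\bar\partial f)(\phi),\qquad V_1=(\partial^2f)(\phi),$$
and write $\{X,Y\}=XY+YX$. Recall that $V$ is real.

\begin{lemma}[Chain rules]\label{lem:chain}
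There are operators $E_1,E_2$ with $\|E_j\|_{\Sone}\lesssim\mathcal D(t)$ such that
\begin{align}
[P,f(\phi)]&=\tfrac12\{V,[P,\phi]\}+\tfrac12\{W,[P,\bar\phi]\}+E_1,\label{chain1}\\
[P,V]&=[P,\phi]V_1+[P,\bar\phi]\overline{V_1}+E_2.\label{chain2}
\end{align}
\end{lemma}

\begin{proof}
Let $I_z^+=(x,x+y)$ and $I_z^-=(x-y,x)$. Direct integration shows that
\begin{equation}\label{whitney}
\frac1{s_1-s_2}=\int_\HH\frac1y\Big(\mathbf 1_{I_z^+}(s_1)\mathbf 1_{I_z^-}(s_2)-\mathbf 1_{I_z^-}(s_1)\mathbf 1_{I_z^+}(s_2)\Big)d\mu(z).
\end{equation}
The kernel of $E_1$ is \eqref{kernel} with the numerator $g(s_1)-g(s_2)$ replaced by
$$f(\zeta_1)-f(\zeta_2)-\tfrac12\big(df(\zeta_1)+df(\zeta_2)\big)(\zeta_1-\zeta_2),\qquad\zeta_j=\phi(s_j).$$
This is the error in the trapezoidal rule, and it vanishes for polynomials of degree at most two. Insert \eqref{whitney}. For each $z$, we may replace $f$ by its remainder $\tilde f$ after the second order Taylor expansion at $\Phi(z)$. With $\beta=|\zeta-\Phi(z)|$,
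$$|\tilde f(\zeta)|\lesssim A^{p-3}(\beta^3+\beta^5),\qquad|d\tilde f(\zeta)|\lesssim A^{p-3}(\beta^2+\beta^4).$$
Write $\zeta_1-\zeta_2=(\zeta_1-\Phi(z))-(\zeta_2-\Phi(z))$. The numerator becomes a sum of boundedly many products $g_1(s_1)g_2(s_2)$. By \eqref{osc}, each satisfies
$$y^{-1}\|g_1\|_{L^2(I_z)}\|g_2\|_{L^2(I_z)}\lesssim A^{p-3}B^3\lesssim A^{p-3}B^2.$$
Thus $E_1$ is an integral of finite rank operators whose trace norms have integral $O(\mathcal D)$.

The numerator for $E_2$ is $k(\zeta_1)-k(\zeta_2)-dk(\zeta_2)(\zeta_1-\zeta_2)$ with $k=\partial f$. It vanishes for affine functions. The remainder $\tilde k$ after the first order expansion at $\Phi(z)$ obeys $|\tilde k|\lesssim A^{p-3}(\beta^2+\beta^4)$ and $|d\tilde k|\lesssim A^{p-3}(\beta+\beta^3)$. The same argument applies.
\end{proof}

Define the shifted Hankel operator
$$H=P\phi\Pi_-\in C^1([0,T];\Stwo),\qquad\|H\|_{\Stwo}\lesssim1 .$$
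It depends only on $P\phi$. The Fourier support of $\bar\phi$ lies in $(-\infty,N]$, so
\begin{equation}\label{vanish}
P\bar\phi\Pi_-=0 .
\end{equation}
We also need three bounds involving the band $P_0$:
\begin{equation}\label{band}
\|P\phi P_0\|_{\Stwo}+\|P\bar\phi P_0\|_{\Stwo}\lesssim1,\quad\|P_0V\Pi_-\|_{\Stwo}+\|P_0W\Pi_-\|_{\Stwo}\lesssim a,\quad\|P_0V_1\|+\|P_0\overline{V_1}\|\lesssim a .
\end{equation}
The first follows from \eqref{kernel}. For the others, note that $N^{1/120}=a$, and use Lemma \ref{lem:comp}(i) together with
$$\|P_0g\Pi_-\|_{\Stwo}^2\approx\int_0^\infty\min\{\xi,N\}|\hat g|^2d\xi\lesssim a^2\|g\|_{H^{\frac12-\frac1{120}}}^2,\qquad\|gP_0\|\lesssim N^{\frac1{120}}\|g\|_{L^{120}}.$$
The last estimate is a consequence of the H\"older and Bernstein inequalities.

By \eqref{szego-approx}, $i\dot H=P[P,f(\phi)]\Pi_-+P(F_0+F_1)\Pi_-$. Insert \eqref{chain1}, and use \eqref{vanish} and the identities $[P,g]\Pi_-=Pg\Pi_-$ and $P[P,g]=PgP^\perp$. We obtain
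\begin{equation}\label{lax}
i\dot H=\tfrac12\big(PVP\,H+H\,\Pi_-V\Pi_-\big)+E_3+E_4,
\end{equation}
where
$$E_3=PE_1\Pi_-+\tfrac12(P\phi P_0)(P_0V\Pi_-)+\tfrac12(P\bar\phi P_0)(P_0W\Pi_-),\qquad E_4=P(F_0+F_1)\Pi_- .$$
By \eqref{band} and \eqref{szego-approx},
\begin{equation}\label{laxerr}
\|E_3\|_{\Sone}\lesssim\mathcal D+a,\qquad\|E_4\|_{\Stwo}\lesssim K^{-4}.
\end{equation}

\subsection{The current}
For $\lambda>0$, let
$$S_\lambda=(1+\lambda^2HH^*)^{-1},\qquad\Gamma_\lambda=1-S_\lambda .$$
Then $\Gamma_\lambda=P\Gamma_\lambda P\ge0$, $\Gamma_\lambda\in C^1([0,T];\Sone)$, and
\begin{equation}\label{gamma}
\Tr\Gamma_\lambda\lesssim\lambda^2,\qquad\|S_\lambda H\|\le(2\lambda)^{-1}.
\end{equation}

\begin{lemma}[Current formula]\label{lem:current}
Let $\chi\in H^1(\R)$ be real, with $\|\chi\|_{L^\infty}\lesssim1$ and $[P,\chi]\in\Sone$. Then
\begin{multline*}
\Big|\frac d{dt}\Tr(\chi\Gamma_\lambda)-\frac1{4\pi}\int_\R V\chi'\,dx\Big|\\
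\lesssim\lambda^{-1}\|V_1[P,\chi]\|_{\Sone}+a\|[P,\chi]\|_{\Sone}+(1+\lambda)(\mathcal D+a)+\lambda^2K^{-4}.
\end{multline*}
\end{lemma}

\begin{proof}
We omit the index $\lambda$. Since $\Pi_-V\Pi_-$ is self-adjoint, \eqref{lax} gives
$$\partial_t(HH^*)=-\tfrac i2[PVP,HH^*]-iEH^*+iHE^*,\qquad E=E_3+E_4 .$$
We have $\dot\Gamma=\lambda^2S\,\partial_t(HH^*)\,S$ and $\lambda^2S[PVP,HH^*]S=[PVP,\Gamma]$. By \eqref{laxerr} and \eqref{gamma},
$$\big\|\dot\Gamma+\tfrac i2[PVP,\Gamma]\big\|_{\Sone}\lesssim\lambda\|E_3\|_{\Sone}+\lambda^2\|E_4\|_{\Stwo}\|H\|_{\Stwo}\lesssim\lambda(\mathcal D+a)+\lambda^2K^{-4}.$$
Let $X=PVP^\perp\chi P$, a product of two Hilbert--Schmidt operators. As $V$ and $\chi$ commute, $[P\chi P,PVP]=X-X^*$. Hence
$$-\tfrac i2\Tr\big(\chi[PVP,\Gamma]\big)=\im\Tr(\Gamma X)=\im\Tr X-\im\Tr(SX).$$
Computing the trace on the Fourier side, and using that $V$ and $\chi$ are real, we find
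$$\im\Tr X=\frac1{4\pi^2}\im\int_0^\infty\xi\,\hat V(\xi)\hat\chi(-\xi)\,d\xi=\frac1{4\pi}\int_\R V\chi'\,dx .$$
Finally $X=-P[P,V][P,\chi]P$. By \eqref{chain2} and \eqref{vanish},
$$P[P,V]=HV_1+(P\phi P_0)(P_0V_1)+(P\bar\phi P_0)(P_0\overline{V_1})+PE_2 .$$
So \eqref{band}, \eqref{gamma} and Lemma \ref{lem:chain} give
$$|\Tr(SX)|\lesssim\lambda^{-1}\|V_1[P,\chi]\|_{\Sone}+a\|[P,\chi]\|_{\Sone}+\mathcal D.\qedhere$$
\end{proof}

\subsection{Construction of the weight}
We apply Lemma \ref{lem:current} to pieces of a step function centered at $z$. Each piece gets its own $\lambda$; this is what makes the result Lipschitz in $z$. Let
$$\sigma_z(s)=\re\frac y{s-z}=-y\,\partial_y\arctan\frac{s-x}y .$$
Then $\int_\R|\sigma_{z^h}(s)|\,dh\le\frac\pi2$ and $y|\nabla_z\sigma_z|\lesssim1$. Since
$$\frac{\sigma_z(s_1)-\sigma_z(s_2)}{s_1-s_2}=-\re\frac y{(s_1-z)(s_2-z)},$$
the operator $[P,\sigma_z]$ has rank at most two. From this formula and \eqref{osc},
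\begin{equation}\label{ranktwo}
\|[P,\sigma_z]\|_{\Sone}\lesssim1,\qquad\|V_1[P,\sigma_z]\|_{\Sone}\lesssim\av{|V_1|^2}_z^{1/2}\lesssim A(z)^{p-2}.
\end{equation}

Let $2^{J-1}<3K\le2^J$. Choose a nonnegative partition of unity $\theta_0,\dots,\theta_J$ on $[0,2^J]$ with $|\theta_j'|\lesssim2^{-j}$. We take $\theta_0$ supported in $[0,2]$, and $\theta_j$ supported in $[2^{j-1},2^{j+1}]$ for $j\ge1$. For $y_0\le y\le y_1$, put $\ell(z)=\log(y_1/y)\le3K$ and
$$\chi_{j,z}=\int_0^{\ell(z)}\theta_j(h)\,\sigma_{z^h}\,dh=\int_y^{y_1}\theta_j\big(\log(y'/y)\big)\,\sigma_{x+iy'}\,\frac{dy'}{y'}.$$
Differentiating the second expression, we see that
\begin{equation}\label{chi}
\|\chi_{j,z}\|_{L^\infty}\le\tfrac\pi2,\qquad\|y\nabla_z\chi_{j,z}\|_{L^\infty}\lesssim\int\theta_j(h)e^{-h}dh+\theta_j(0)+\|\theta_j'\|_{L^\infty}\lesssim2^{-j}.
\end{equation}
Moreover $\sum_j\chi_{j,z}(s)=\arctan\frac{s-x}y-\arctan\frac{s-x}{y_1}$. Therefore
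\begin{equation}\label{mainterm}
\frac1{4\pi}\sum_j\int V\chi_{j,z}'\,ds=\tfrac14\big(\av V_z-\av V_{x+iy_1}\big).
\end{equation}
With a small constant $\eta\in(0,1)$ to be fixed, define
$$\lambda_j=\eta^{-1}K^{-1/12}\,2^{3j/4},\qquad\Theta(t,z)=32\nu\sum_{j=0}^J\Tr\big(\chi_{j,z}\Gamma_{\lambda_j}\big).$$
Let $\varpi$ be the probability density on $[0,3K]$ proportional to $(1+h)^{-3/4}$. Our choice of $\lambda_j$ gives
\begin{equation}\label{sums}
\sum_j2^{-j}\lambda_j^2\lesssim\eta^{-2}a,\qquad\sum_j(1+\lambda_j)\lesssim\eta^{-1}a^2,\qquad\sum_j\frac{\theta_j(h)}{\lambda_j}\lesssim\eta a\,\varpi(h)\quad(h\le3K).
\end{equation}
By \eqref{gamma} and \eqref{chi}, $y|\nabla_z\Theta|\lesssim\eta^{-2}a$. Also $\Theta=0$ at $y=y_1$.

Let $\mathcal Tg(z)=\int_0^{\ell(z)}\varpi(h)g(z^h)\,dh$. By Jensen's inequality, $8\nu\av V_z\ge16|\Phi|^{p-1}\ge A^{p-1}-16$. We sum Lemma \ref{lem:current} over $j$, using \eqref{top}, \eqref{ranktwo}, \eqref{mainterm}, \eqref{sums} and $aK=a^4$. The result is
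$$\partial_t\Theta\ge A^{p-1}-C\eta a\,\mathcal T(A^{p-2})-C_\eta(a^4+a^2\mathcal D),$$
with $C$ independent of $\eta$. Now fix $\eta$ so that $C\eta\le\frac12$. Since $aA^{p-2}\le A^{p-1}+a^4$, we obtain
\begin{equation}\label{Theta}
\partial_t\Theta\ge(1-\tfrac12\mathcal T)A^{p-1}-C(a^4+a^2\mathcal D)\qquad(y_0\le y\le y_1).
\end{equation}

The operator $\mathcal T$ is positive and is a contraction in $L^\infty$. On functions that vanish at $y=y_1$, extended by zero above, it is an average of the maps $g\mapsto g(z^h)$. So it preserves this class and does not increase $\sup y|\nabla g|$. Set
$$\rho_0=C_1\sum_{n\ge0}2^{-n}\mathcal T^n\Theta\qquad(y_0\le y\le y_1).$$
Extend $\rho_0$ by zero for $y\ge y_1$, and by $\rho_0(t,x+iy_0)$ for $y\le y_0$. Then \eqref{rho1} holds. For $y\le y_0$ we have $|\Phi(z)-\Phi(x+iy_0)|\lesssim y_0^{1/2}\|\phi\|_{H^1}\lesssim1$, so $A(z)\lesssim A(x+iy_0)$. Apply $(1-\frac12\mathcal T)^{-1}$ to \eqref{Theta}, and use \eqref{top} for $y\ge y_1$. For a suitable constant $C_1$, we get on all of $\HH$
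\begin{equation}\label{rho3}
\partial_t\rho_0\ge A^{p-1}-\Upsilon_0(t),\qquad\Upsilon_0=C(a^4+a^2\mathcal D).
\end{equation}

\subsection{Closing the estimate}\label{sec:interaction}
It remains to bound the time integral of $\mathcal D$. For this we test $\rho_0$ against the energy density of $\phi_+$.

\begin{proof}[Proof of Proposition \ref{prop:weight}]
Let $X_q=\int_0^T\!\int A^q\gamma_\phi^2\,d\mu\,dt$. These numbers are finite, $X_0\lesssim T$, and $\int_0^T\mathcal D\,dt\lesssim X_{p-3}$ by \eqref{LP}. Note that $\gamma_\phi^2\,d\mu=2(|\partial\Phi|^2+|\bar\partial\Phi|^2)\,dxdy$. Since $\|\phi_-\|_{H^1}^2\lesssim N$,
\begin{equation}\label{small}
\int_{y<y_1}|\bar\partial\Phi|^2\,dxdy\lesssim y_1N=K^{-40},\qquad\int_{y<y_1}|\nabla\av{F_0+F_1}|^2\,dxdy\lesssim K^{-8}.
\end{equation}

Let $Y(z)=\av{f(\phi)}_z-f(\Phi(z))$. Expand $f$ at $\Phi(z)$. The linear term has Poisson mean zero, so \eqref{osc} gives $|Y|\lesssim A^{p-2}B$. By \eqref{szego-approx},
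$$i\partial_t\,\partial\Phi=(\partial f)(\Phi)\,\partial\Phi+(\bar\partial f)(\Phi)\,\overline{\bar\partial\Phi}+\partial Y+\partial\av{F_0+F_1}.$$
The first term on the right does not affect $|\partial\Phi|^2$, because $\partial f$ is real. The weight $\rho_0$ is $O(a^4)$ and vanishes for $y\ge y_1$, and $|(\bar\partial f)(\Phi)|\lesssim K^2$. Hence, by \eqref{small},
$$\frac d{dt}\int\rho_0|\partial\Phi|^2\,dxdy=\int\partial_t\rho_0\,|\partial\Phi|^2\,dxdy+2\im\int\rho_0\,\overline{\partial\Phi}\,\partial Y\,dxdy+O(1).$$
We integrate by parts in the last integral. The function $\overline{\partial\Phi}$ is antiholomorphic, so the derivative falls on $\rho_0$ alone. There is no boundary term, since $\|Y(\cdot+iy)\|_{L^2}\to0$ as $y\to0$ and $\phi\in H^1$. By \eqref{rho1} and \eqref{LP}, this integral is
$$\lesssim a\int A^{p-2}\gamma_\phi B\,d\mu\lesssim a\int A^{p-2}\gamma_\phi^2\,d\mu .$$
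Now integrate in time and use \eqref{rho3}. By \eqref{top} and \eqref{small}, the contribution of $\bar\partial\Phi$ to $X_{p-1}$ is $O(K)$. We arrive at
$$X_{p-1}\lesssim a^4+a^2X_{p-3}+aX_{p-2}.$$
By Young's inequality, $X_{p-1}\lesssim a^4+a^{p-1}X_0\lesssim a^4$. Finally $p-3\le\frac{p-1}2$ because $p\le5$, so
$$\int_0^T\mathcal D\,dt\lesssim X_{p-3}\le(X_0X_{p-1})^{1/2}\lesssim a^2\sqrt T .$$
Together with \eqref{rho3}, this proves \eqref{rho2}.
\end{proof}

\section{The difference estimate: Proof of Proposition \ref{prop:diff}}\label{sec:diff}

Let $w=u-v$. Then $f(u)-f(v)=U_1w+U_2\bar w$, where
\begin{equation}\label{U}
U_1=\int_0^1(\partial f)(v+\theta w)\,d\theta\in\R,\qquad U_2=\int_0^1(\bar\partial f)(v+\theta w)\,d\theta .
\end{equation}
Lemma \ref{lem:comp}(i) applies to both potentials. We first enlarge the weight so that it accounts for the left-moving waves. Put
$$A_1(t,z)=1+|\av{v(t)}_z|+|\av{w_-(t)}_z| .$$

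\begin{lemma}\label{lem:rho}
There are functions $\rho(t,z)$ and $\Upsilon(t)\ge0$ such that
\begin{gather}
|\rho(t,z)-\rho(t,z')|\lesssim1+a\,d(z,z'),\qquad|\rho|\lesssim1+a\min\{K,\log_+(1/y)\},\label{w1}\\
\partial_t\rho\ge A_1^{p-1}-\Upsilon(t),\qquad\int_0^T\Upsilon\,dt\lesssim a^4\sqrt T.\label{w2}
\end{gather}
Moreover, $|\partial_t\rho|/(1+\log_+(1/y))^4$ is bounded.
\end{lemma}

\begin{proof}
Let $k$ be $r$ or $w_-$. By \eqref{frame} and Lemma \ref{lem:comp}(i), $k(0)$ and $G=(\partial_t-2\partial_x)k$ are $O(1)$ in $H^{1/4}\subset L^{p-1}$. We have
$$k(t,x)=k(0,x+2t)+\int_0^tG(t',x+2(t-t'))\,dt' .$$
Convolve with the Poisson kernel and apply Minkowski's inequality. This gives $\int_0^T|\av{k(t)}_z|^{p-1}dt\lesssim1$, uniformly in $z$. By Lemma \ref{lem:chiral}, $A_1\lesssim A+|\av r|+|\av{w_-}|$. So we may take
$$\rho=C\rho_0+C\int_0^t\big(|\av r_z|^{p-1}+|\av{w_-}_z|^{p-1}\big)dt',\qquad\Upsilon=C\Upsilon_0 .$$
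The last assertion follows from \eqref{bloch}.
\end{proof}

Next we remove the action of $w_-$ on $w_+$. Define
$$Z_+(t)=-i\int_0^t\big(\Pi_+(U_1w_-+U_2\overline{w_-})+L_mw_+\big)dt',\qquad g=w_+-Z_+ .$$

\begin{lemma}[Transversal smoothing]\label{lem:trans}
We have $\|Z_+(t)\|_{H^{2/5}}\lesssim T^{1/20}\sup_{t'\le t}\|w(t')\|_{H^{1/5}}$.
\end{lemma}

\begin{proof}
The term $L_mw_+$ is harmless. By H\"older's inequality, $\|(\partial_t-2\partial_x)w_-\|_{L^2}\lesssim\|w\|_{H^{1/5}}$. Let $U$ be $U_1$ or $U_2$, multiplied by the indicator function of a subinterval of $[0,T]$. By Duhamel's formula, it suffices to show that $J(x)=\int U(t,x)k(x+2t)\,dt$ satisfies $\|J\|_{H^{2/5}}\lesssim T^{1/20}\|k\|_{L^2}$.

A change of variables gives
$$\Delta_hJ(x)=\int\big(U(t-\tfrac h2,x+h)-U(t,x)\big)k(x+2t)\,dt .$$
Apply the Cauchy--Schwarz inequality in $t$, and then Lemma \ref{lem:comp}(i). The endpoints of the subinterval contribute $O(|h|^{1/2})$. For $|h|\le1$ we obtain
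$$\|\Delta_hJ\|_{L^2}\lesssim\|k\|_{L^2}\min\{|h|^{0.49},T^{1/2}\}\le\|k\|_{L^2}\,|h|^{0.44}\,T^{1/20}.$$
Similarly $\|J\|_{L^2}\lesssim T^{1/2}\|k\|_{L^2}$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
\textit{Step 1: the weighted norm.} For a small $\kappa>0$, set
$$\omega=y^{1/2}e^{-\kappa\rho/a},\qquad\|k\|_t^2=\|k\|_{L^2}^2+\int\omega(t,z)\gamma_k^2\,d\mu .$$
By \eqref{w1}, there is $\kappa_0\in(0,1)$ such that, for $\kappa\le\kappa_0$,
$$e^{\kappa|\rho(z)-\rho(z')|/a}\lesssim e^{d(z,z')/20},\qquad e^{\kappa|\rho|/a}\lesssim\max\{1,y^{-1/20}\}.$$
Unless indicated, the constants below are independent of $\kappa\le\kappa_0$. By \eqref{submean} and \eqref{w1},
\begin{gather}
\|k\|_{H^{1/5}}^2\lesssim\|k\|_t^2\le\|k\|_{L^2}^2+\int\omega\,(1+\log_+\tfrac1y)^4\gamma_k^2\,d\mu\lesssim\|k\|_{H^{3/10}}^2,\label{n1}\\
e^{-C\kappa K}\|k\|_{H^{1/4}}\lesssim\|k\|_t\lesssim e^{C\kappa K}\|k\|_{H^{1/4}}.\label{n2}
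\end{gather}

Equation \eqref{NLS} is invariant under $x\mapsto-x$, which exchanges $\Pi_+$ and $\Pi_-$. Applying all our constructions to the reflected solutions gives a second decomposition $w_-=\tilde g+Z_-$, in its own moving frame. It comes with its own weighted norm, which we also denote by $\|\cdot\|_t$, and its own function $\tilde\Upsilon$. Let
$$\mathcal N(t)=\sup_{t'\le t}\big(\|g(t')\|_{t'}^2+\|\tilde g(t')\|_{t'}^2\big).$$
By Lemma \ref{lem:trans} and \eqref{n1}, $\sup_{t'\le t}\|w\|_{H^{1/5}}\lesssim\mathcal N^{1/2}+T^{1/20}\sup_{t'\le t}\|w\|_{H^{1/5}}$. Hence, for small $T_0$,
\begin{equation}\label{Zbound}
\|Z_\pm(t)\|_{H^{2/5}}^2+\|w_+(t)\|_t^2\lesssim\mathcal N(t).
\end{equation}

\textit{Step 2: the equation for $g$.} We have $g=\Pi_+g$ and
$$i\partial_tg=\Pi_+(U_1g+U_2\bar g)+F_2,\qquad F_2=\Pi_+(U_1Z_++U_2\overline{Z_+}).$$
The product law $H^{2/5}\cdot H^{2/5}\subset H^{3/10}$ and \eqref{Zbound} give $\|F_2\|_{H^{3/10}}^2\lesssim\mathcal N$. They also show that $g$ is Lipschitz in time with values in $H^{3/10}$. In view of \eqref{n1}, this justifies differentiating $\|g\|_t^2$. H\"older's inequality gives $\frac d{dt}\|g\|_{L^2}^2\lesssim\|g\|_{L^3}^2+\|g\|_{L^2}\|F_2\|_{L^2}\lesssim\mathcal N$.

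Recall that $\partial\av k_z=\frac1{2\pi i}\int k(s)(s-z)^{-2}ds$, which vanishes for $k=\bar g$. Let $U_j^z$ be the constants obtained from \eqref{U} by replacing $v,w$ with $\av v_z,\av w_z$. Then
$$i\partial_t\,\partial\av g_z=U_1^z\,\partial\av g_z+\frac1{2\pi i}\int\frac{(U_1-U_1^z)g+(U_2-U_2^z)\bar g}{(s-z)^2}\,ds+\partial\av{F_2}_z .$$
Put $\Lambda=(A_1+|\av{w_+}|)^{p-2}$ and $\beta=|v-\av v_z|+|w-\av w_z|$. Then $|U_j-U_j^z|\lesssim\Lambda(z)(\beta+\beta^4)$. By \eqref{osc},
$$\av{|U_j-U_j^z|^{3/2}}_z^{2/3}\lesssim\Lambda\,(B_v+B_w).$$
The number $U_1^z$ is real, and $\gamma_g=\sqrt2\,y|\partial\av g|$. So H\"older's inequality yields
$$|\partial_t\gamma_g^2|\lesssim\Lambda\gamma_g\,(B_v+B_w)\,\av{|g|^3}_z^{1/3}+\gamma_g\gamma_{F_2}.$$
By \eqref{bloch}, the weight $\Omega=\omega\Lambda$ satisfies the hypothesis of Lemma \ref{lem:emb}. By \eqref{LP}, $\|B_v+B_w\|_{L^2(d\mu)}\lesssim1$. Lemma \ref{lem:emb}(i) and the Cauchy--Schwarz inequality now give
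\begin{equation}\label{growth}
\int\omega\,|\partial_t\gamma_g^2|\,d\mu\lesssim\int\omega\Lambda\gamma_g^2\,d\mu+\mathcal N .
\end{equation}

\textit{Step 3: the contribution of $w_+$.} We have $\Lambda\lesssim A_1^{p-2}+|\av{w_+}|^3$ and $\gamma_g\le\gamma_{w_+}+\gamma_{Z_+}$. By Lemma \ref{lem:emb}(ii) with $\Omega=\omega$,
$$\int\omega|\av{w_+}|^3\gamma_{w_+}^2\,d\mu\lesssim\|w_+\|_t^2\,\|w_+\|_{\dot H^{1/2}}^2\lesssim\mathcal N .$$
By \eqref{bloch}, \eqref{n1} and \eqref{Zbound}, also $\int\omega|\av{w_+}|^3\gamma_{Z_+}^2\,d\mu\lesssim\mathcal N$. So $\Lambda$ may be replaced by $A_1^{p-2}$ in \eqref{growth}.

\textit{Step 4: conclusion.} Since $\partial_t\omega=-\frac\kappa a\,\omega\,\partial_t\rho$, we deduce from \eqref{w2} that
$$\frac d{dt}\|g\|_t^2\le\int\omega\Big(CA_1^{p-2}-\frac\kappa aA_1^{p-1}+\frac\kappa a\Upsilon\Big)\gamma_g^2\,d\mu+C\mathcal N .$$
Because $p\le5$,
$$CA_1^{p-2}-\frac\kappa aA_1^{p-1}\le C_\kappa a^{p-2}\le C_\kappa K .$$
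The same estimates hold for $\tilde g$. Therefore
$$\mathcal N(t)\le\mathcal N(0)+\int_0^t\big(C_\kappa K+a^{-1}(\Upsilon+\tilde\Upsilon)\big)\mathcal N\,dt' .$$
By Gronwall's inequality and \eqref{w2}, $\mathcal N(t)\le\mathcal N(0)\exp(C_\kappa K\sqrt T)$. Since $Z_\pm(0)=0$, \eqref{n2} and \eqref{Zbound} give
$$\|w(t)\|_{H^{1/4}}\le C\exp\big(C\kappa K+C_\kappa K\sqrt T\big)\|w(0)\|_{H^{1/4}}.$$
We choose $\kappa$ small, then $T_0$ small, and then $K_0$ large.
\end{proof}

\section{Well-posedness: Proof of Theorem \ref{thm:main}}\label{sec:wp}

We return to the original frame and use the classical theory for the values of $s$ in part (iv). Equation \eqref{NLS} is locally well-posed in $H^s$ by a contraction argument. The solution persists while its $L^\infty$ norm is bounded, because $\|f(v)\|_{H^s}\lesssim\|v\|_{L^\infty}^{p-1}\|v\|_{H^s}$. For $s\ge1$ it conserves mass and energy. By the symmetry $u\mapsto\bar u(-t)$, it suffices to consider positive times.

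\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{Step 1: an $H^{1/2}$ bound.} Let $v$ be an $H^{5/4}$ solution with $\|v(0)\|_{H^{1/2}}\le R_0$. The conservation laws give
$$\|v(t)\|_{H^{1/2}}^2\le C(R_0)+C\|v(t)-v(0)\|_{L^{p+1}}^{p+1}.$$
Take $R>R_0$ with $R^2>C(R_0)+1$. While $\|v\|_{H^{1/2}}\le R$, the equation bounds $\partial_tv$ in $H^{-1/2}$. By interpolation, $\|v(t)-v(0)\|_{L^{p+1}}\le C(R)t^\theta$ for some $\theta>0$. By continuity, there is $T_1=T_1(R_0)>0$ such that $\|v(t)\|_{H^{1/2}}\le R$ for $t\le T_1$, as long as $v$ exists.

\textit{Step 2: regular solutions.} Fix $\epsilon\in(0,\frac1{16}]$, and let $T=\min\{T_1,T_0(R,\epsilon)\}$. Choose $K\ge K_0$ with
$$e^{K/2}\ge2\big(\|v(0)\|_{L^2}+\|\partial_xv(0)\|_{H^{1/4}}\big).$$
Suppose that $\|v\|_{H^1}\le e^K$ on $[0,t]\subset[0,T]$. Apply Proposition \ref{prop:diff} with $u=v(\cdot,\cdot+h)$, divide by $|h|$, and let $h\to0$. We get
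\begin{equation}\label{H54}
\|\partial_xv(t)\|_{H^{1/4}}\le e^{\epsilon K}\|\partial_xv(0)\|_{H^{1/4}},
\end{equation}
and hence $\|v(t)\|_{H^1}\le\frac12e^K$. By continuity, $v$ exists on $[0,T]$ and satisfies these bounds there. Note that $T$ does not depend on $K$.

\textit{Step 3: existence and uniqueness.} Let $\|u_0\|_{H^{1/2}}\le R_0$, and let $v_n$ be the solution with datum $\mathbf 1_{|D|\le2^n}u_0$. For large $n$, Step 2 applies to $v_n$ with $e^K=2^{2n}$. So every weak solution $u$ on $[0,T']\subset[0,T]$ that is bounded by $R$ in $H^{1/2}$ satisfies
\begin{equation}\label{compare}
\sup_{t\le T'}\|u(t)-v_n(t)\|_{H^{1/4}}\le2^{2\epsilon n}\|u(0)-v_n(0)\|_{H^{1/4}}.
\end{equation}
Since $\|u_0-v_n(0)\|_{H^{1/4}}\lesssim2^{-n/4}$, the choice $u=v_{n+1}$ shows that $(v_n)$ converges in $C([0,T];H^{1/4})$. The sequence is bounded in $H^{1/2}$, so it also converges in $C([0,T];L^q)$ for $2\le q<\infty$. The limit is a weak solution with datum $u_0$.

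Now take any weak solution with this datum, and enlarge $R$ so that it bounds the solution. By \eqref{compare}, the solution equals $\lim v_n$ on an interval whose length depends only on its $H^{1/2}$ bound. Iterating, we obtain uniqueness. The existence time depends only on $R_0$, so there is a maximal solution, and it satisfies (iii) and (i).

\textit{Step 4: conservation and continuity.} Mass is conserved in the limit, and $\mathcal E(u(t))\le\mathcal E(u_0)$ by weak lower semicontinuity. By uniqueness, this inequality holds with any initial time and in both time directions. So the energy is constant. Therefore the Hilbert norm $(\|u\|_{L^2}^2+\|(m^2+D^2)^{1/4}u\|_{L^2}^2)^{1/2}$ is continuous in time. As $u$ is weakly continuous in $H^{1/2}$, it is strongly continuous.

Let $u_0^k\to u_0$ in $H^{1/2}$, and choose $R_0$ to bound all these data. Apply \eqref{compare} to the solutions $u^k$ and $u$. Letting $k\to\infty$ and then $n\to\infty$, we see that $u^k\to u$ in $C([0,T];H^{1/4})$. If $t_k\to t$, then $u^k(t_k)\rightharpoonup u(t)$ in $H^{1/2}$, and the Hilbert norms converge by the conservation laws. Thus $u^k\to u$ in $C([0,T];H^{1/2})$. Iteration gives (ii).

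\textit{Step 5: regularity.} Let $u_0\in H^s$ and $\sigma=\min\{s,1\}$, and take $2\epsilon<\sigma-\frac12$. By \eqref{compare} and \eqref{H54}, on $[0,T]$,
$$\|v_{n+1}-v_n\|_{H^{1/4}}\lesssim2^{(2\epsilon+\frac14-\sigma)n},\qquad\|v_{n+1}-v_n\|_{H^{5/4}}\lesssim2^{(2\epsilon+\frac54-\sigma)n}.$$
Since $\|k\|_{L^\infty}\lesssim\|k\|_{H^{1/4}}^{3/4}\|k\|_{H^{5/4}}^{1/4}$, we get $\|v_{n+1}-v_n\|_{L^\infty}\lesssim2^{(2\epsilon+\frac12-\sigma)n}$, which is summable. So $u$ is bounded on $[0,T]\times\R$. The classical $H^s$ solution coincides with $u$, and therefore persists on $[0,T]$. As $T$ depends only on $s$ and $R_0$, iteration proves (iv).

If $\nu=1$, mass and energy control the $H^{1/2}$ norm, and (iii) gives $T_\pm=\infty$.
\end{proof}

\section{Orbital stability: Proof of Theorem \ref{thm:stab}}\label{sec:stab}

The map $u(t,x)\mapsto e^{-ic^2t/2}u(t,cx)$ turns \eqref{cNLS} into \eqref{NLS} with $m=c^2/2$ and $\nu=-1$. So Theorem \ref{thm:main} applies. Let $R_c=c^{\frac{p+3}{2(p-1)}}$. We use the following variational facts, which hold for $3\le p<5$ and large $c$ and do not involve the flow.
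\begin{enumerate}[(a)]
\item $\mathcal J_c(M)<0$ \cite[Lemma 3.1]{HJ}.
\item There is $R_c'<R_c$ such that $\mathcal M(u)\le2M$, $\mathcal E_c(u)<0$ and $\|\sqrt{\mathcal H_c}u\|_{L^2}\le R_c$ imply $\|\sqrt{\mathcal H_c}u\|_{L^2}\le R_c'$ \cite[Corollary 2.4]{HJ}.
\item Minimizing sequences for $\mathcal J_c(M)$ are precompact in $H^{1/2}$ up to translations (\cite{BGV} and \cite[Section 3]{HJ}).
\item Every minimizer has the form $e^{i\theta}Q_c(\cdot-x_0)$ \cite[Theorem 1.3(i)]{HJ}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
By (a) and (b), a datum close to $Q_c$ has negative energy, mass at most $2M$, and $\|\sqrt{\mathcal H_c}u_0\|_{L^2}<R_c$. The solution is continuous in $H^{1/2}$ and conserves mass and energy. So (b) gives $\|\sqrt{\mathcal H_c}u(t)\|_{L^2}\le R_c'$ on its maximal interval. By Theorem \ref{thm:main}, it is global and unique in $L^\infty_{\rm loc}(\R;H^{1/2})$.

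We finish with the argument of Cazenave and Lions \cite{CL}. If stability fails, there are solutions $u_n$ and times $t_n$ such that $u_n(0)\to Q_c$, while $u_n(t_n)$ has distance at least $\epsilon/2$ from the orbit of $Q_c$. The functions $(M/\mathcal M(u_n))^{1/2}u_n(t_n)$ are admissible for large $n$, and their energies tend to $\mathcal J_c(M)$. By (c) and (d), a subsequence approaches the orbit of $Q_c$. This is a contradiction.
\end{proof}

\appendix

\section{The Szeg\H{o} equation}\label{sec:szego}

\begin{theorem}
Let $3\le p\le5$. The equation $i\partial_tu=\Pi_+(|u|^{p-1}u)$ is globally well-posed in $\Pi_+H^{1/2}(\R)$. Solutions are unique in $L^\infty_{\rm loc}(\R;\Pi_+H^{1/2})$, and $H^s$ regularity persists for the values of $s$ in Theorem \ref{thm:main}(iv).
\end{theorem}

\begin{proof}
This is the first equation in \eqref{frame}, with $m=0$, $\nu=1$ and $v_-=0$. Lemma \ref{lem:chiral} holds with $\phi=\psi=v$ and $F_0=F_1=0$, and Section \ref{sec:weight} uses nothing else about $v$. In Section \ref{sec:diff} we have $w_-=Z_+=0$, and the reflected construction is not needed. So Proposition \ref{prop:diff} holds for this equation.

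For $H^1$ solutions, both $\|u\|_{L^2}$ and $\||D|^{1/2}u\|_{L^2}$ are conserved. This replaces Step 1 of Section \ref{sec:wp}. Steps 2--5 then apply, with $\||D|^{1/2}u\|_{L^2}^2$ in place of the energy and $u\mapsto\bar u(-t,-x)$ as the time reversal. The $H^{1/2}$ norm is bounded uniformly in time, so the solutions are global.
\end{proof}

\end{document}
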